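\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\RV}{\operatorname{RV}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ol}{\overline}

\title{Decidability of the maximal abelian extension\\ of a local function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

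\begin{abstract}
The maximal abelian extension of $\Ff_q((t))$ has decidable first-order theory as a valued field with a constant for $t$.
So does the maximal $n$-step solvable extension, for every $n \ge 1$.
We give explicit axioms for these fields.
Without the constant, the theory of $\Ff_q((t))^{\ab}$ depends only on the characteristic, and the set of sentences which hold for all $q$ is decidable.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $p$ is a prime, $q$ is a power of $p$, and valued fields are structures in the language of rings with a predicate for the valuation ring.
We put $k = \Ff_q((t))$, let $k_1 = k^{\ab}$ be its maximal abelian extension, and let $k_{n+1} = k_n^{\ab}$.
Each $k_n$ carries a unique extension of the $t$-adic valuation.

Local fields of characteristic zero are decidable, by the work of Tarski, Ax, Kochen, and Ershov.
The corresponding questions for $\Ff_q((t))$ and for $\Qq_p^{\ab}$ are well known; see the survey \cite{Ko}.
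We consider the field $\Ff_q((t))^{\ab}$, where two difficulties meet.
This field is imperfect, and it has infinitely many immediate Artin--Schreier extensions.
As far as we know its decidability has been open.
Fact~\ref{fact:known} lists the closest earlier results.

\begin{fact}
\label{fact:known}
\leavevmode
\begin{enumerate}
\item The existential theory of a non-trivially valued henselian field of characteristic $p$ is decidable if that of its residue field is \cite{AF}.
This applies to $k$ and to each $k_n$, but it does not allow $t$ as a coefficient.
\item The existential theory of $k$ with a constant for $t$ is decidable if one assumes resolution of singularities \cite{DS}, or a consequence of local uniformization \cite{ADF}; see also \cite{Di}.
\item Tame and separably tame fields satisfy Ax--Kochen--Ershov principles \cite{Ku-tame, KP}.
The Hahn field $\Ff_q((t^{\Qq}))$ is decidable with a constant for $t$ \cite{Li}; see also \cite{AB}.
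\item Decidability of $\Qq_p^{\ab}$ reduces to decidability of the perfect hull of $\ol{\Ff}_p((t))$ with a constant for $t$ \cite{Ka}.
\item Perfectoid fields satisfy Ax--Kochen--Ershov principles in which the residue field is replaced by the valuation ring modulo a pseudo-uniformizer.
In particular the perfect hull of $\Ff_p(t)^h$ is an elementary substructure of the perfect hull of $\Ff_p((t))$ \cite{JK}.
\end{enumerate}
\end{fact}

The fields $k_n$ are not separably tame, so (3) does not apply to them.
The results in (4) and (5) allow defect, but they are reductions and do not supply a decision procedure.

\begin{theorem}
\label{thm:main}
Let $n \ge 1$.
\begin{enumerate}
\item The theory of the valued field $k_n$, with a constant for $t$, is decidable.
\item The maximal $n$-step solvable extension of the henselization $\Ff_q(t)^h$ is an elementary substructure of $k_n$.
\item Without the constant, the theory of $k_n$ depends only on $p$ and on whether $n = 1$.
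\end{enumerate}
\end{theorem}

In particular one can decide whether a variety over $\Ff_q(t)$ has a point over some abelian extension of $\Ff_q((t))$.
As $t$ is a $p$-basis of $k_n$, the derivation $d/dt$ is definable from $t$, so $k_n$ is also decidable as a valued differential field.
We do not assume resolution of singularities or local uniformization.

Theorem~\ref{thm:main} comes from an axiomatization.
Write $\wp(x) = x^p - x$.
For $\Gamma = \Zz[1/p]$ or $\Gamma = \Qq$, let $T_p(\Gamma)$ be the theory of valued fields $(K,v)$ with the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item $K$ is henselian of characteristic $p$, with algebraically closed residue field.
\item The value group is elementarily equivalent to $\Gamma$.
\item If $K'/K$ is a finite Galois extension with group $\{\sigma_1,\ldots,\sigma_m\}$ and $\varepsilon$ is a positive element of the value group of $K$, then there are $\theta_1,\ldots,\theta_m$ in the valuation ring of $K'$ with $v(\det(\sigma_i\theta_j)) < \varepsilon$.
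\item $[K:K^p] = p$, and $K^p$ is dense in $K$.
\item Suppose that $m$ is prime to $p$, that $K' = K(u)$ has degree $m$ over $K$, and that $u^m \in K^\times$.
Then for every integer $j$ the line $Ku^j$ has infinite image in $K'/\wp(K')$.
\end{enumerate}
Extensions of a given degree of a henselian field are uniformly interpretable in it, together with their valuations.
With Fact~\ref{fact:groups} below, this shows that $T_p(\Gamma)$ is a first-order theory which is recursively axiomatized, uniformly in $p$.

\begin{theorem}
\label{thm:complete}
Let $K$ and $L$ be models of $T_p(\Gamma)$ and let $A$ be a common valued subfield such that $K/A$ and $L/A$ are regular field extensions.
Then $K$ and $L$ are elementarily equivalent over $A$.
Consequently $T_p(\Gamma)$ is complete and decidable, and every regular extension of models is elementary.
\end{theorem}

We show that $k_1$ is a model of $T_p(\Zz[1/p])$ and that $k_n$ is a model of $T_p(\Qq)$ for $n \ge 2$.
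This also gives a decision procedure for all local function fields at once.

\begin{corollary}
\label{cor:uniform}
The set of sentences which hold in the maximal abelian extension of every local field of positive characteristic is decidable.
\end{corollary}

Theorem~\ref{thm:complete} resembles the corresponding statement for $\omega$-free pseudo algebraically closed fields, and our proof is modelled on the embedding lemma of Jarden and Kiehne \cite{JKi}.
We fix a homomorphism of absolute Galois groups first, and then construct a field embedding which induces it.
For this we need rational points on twisted forms of discs.
The discs come from two theorems of Kuhlmann \cite{Ku-I, Ku-II}.
The points come from an averaging argument of the kind that Tate introduced in \cite{Ta}; axiom (A3) is a first-order form of his almost \'etaleness, or of deep ramification in the sense of \cite{CG}.
We pass from the perfect hull back to the field by density, as is done for separably tame fields in \cite{Ku-tame}.

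\subsection{Conventions and background}
For a field $K$ we write $\ol K$, $K^{\sep}$, $K^{\perf}$ for the algebraic closure, separable closure, and perfect hull, and $G_K = \operatorname{Aut}(\ol K/K)$.
An extension $K/A$ is \textbf{regular} if it is separable and $A$ is algebraically closed in $K$.
In that case $G_K \to G_A$ is onto.
Elementary extensions are regular, and regularity is transitive.

If $K$ is valued then $\Oo_K$, $\mathfrak m_K$, $vK$, $Kv$, $K^h$ are its valuation ring, maximal ideal, value group, residue field, and henselization.
An \textbf{embedding} of valued fields pulls back the valuation ring to the valuation ring.
Let $\RV(K) = K^\times/(1+\mathfrak m_K)$, with quotient map $\rv$.
There is an exact sequence
\[
1 \to (Kv)^\times \to \RV(K) \to vK \to 0.
\]
An \textbf{RV-embedding} is a homomorphism $\RV(K) \to \RV(L)$ which restricts to the multiplicative part of a field embedding $Kv \to Lv$ and induces an embedding of ordered groups $vK \to vL$.

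The first fact is standard ramification theory \cite[Chapter 5]{EP}.
We put $\mu = \ol\Ff_p^\times$.

\begin{fact}
\label{fact:ramification}
\leavevmode
\begin{enumerate}
\item An embedding of a valued field $F$ into a henselian field $N$ extends uniquely to $F^h$.
If $H/F^h$ is finite and unramified, then each extension of the residue map to an embedding $Hv \to Nv$ is induced by a unique extension $H \to N$.
\item Let $K$ be henselian with separably closed residue field of characteristic $p$.
For $\sigma \in G_K$ and $x \in \ol K^\times$ let $\chi_\sigma(vx)$ be the residue of $\sigma(x)/x$.
Then $\sigma \mapsto \chi_\sigma$ is a well-defined surjection $G_K \to \Hom(v\ol K/vK, \mu)$.
Its kernel $P_K$ is the unique Sylow pro-$p$ subgroup of $G_K$.
\end{enumerate}
\end{fact}

Case (a) of Fact~\ref{fact:curves} is Kuhlmann's henselian rationality theorem \cite[Theorem 1.3]{Ku-II}.
Cases (b) and (c) follow from his generalized stability theorem \cite[Theorem 1.1]{Ku-I}, according to which $B(y)$ is defectless in those cases.
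There is no restriction on the rank.

\begin{fact}
\label{fact:curves}
Let $B$ be an algebraically closed valued field, $F$ a valued function field in one variable over $B$, and $H = F^h$.
Exactly one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item $H/B$ is immediate, and $H = B(y)^h$ for some $y$.
\item $vH/vB \cong \Zz$ and $Hv = Bv$, and $H = B(y)^h$ for every $y \in H$ whose value generates $vH/vB$.
\item $vH = vB$ and $Hv$ is a function field in one variable over $Bv$.
The extension $H/B(y)^h$ is finite and unramified for every $y \in \Oo_H$ whose residue is a separating transcendence basis of $Hv/Bv$.
\end{enumerate}
\end{fact}

We use Robinson's quantifier elimination for the theory ACVF of algebraically closed non-trivially valued fields; see \cite{HHM}.
It implies that a subset of the line which is definable over a model is a Boolean combination of points and balls defined over that model.
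By Fact~\ref{fact:ramification}.1, the henselization of a subfield lies in its definable closure.

Call a non-zero ordered abelian group $\Delta$ \textbf{regularly dense} if $m\Delta$ meets every open interval $(\alpha,\beta)$ with $\alpha<\beta$, for every $m \ge 1$.
Equivalently, $\Delta$ is dense in its divisible hull.
Both $\Zz[1/p]$ and $\Qq$ are regularly dense.

\begin{fact}[\cite{RZ, We}]
\label{fact:groups}
The complete theory of a regularly dense group $\Delta$ is determined by the indices $[\Delta:\ell\Delta] \in \mathbb N \cup \{\infty\}$ for prime $\ell$.
It eliminates quantifiers after adding predicates for the subgroups $m\Delta$.
\end{fact}

We end this section with two general observations.
The first is a quantitative version of the linear independence of automorphisms.

\begin{lemma}
\label{lem:average}
Let $K$ be a henselian field satisfying {\rm (A3)}, let $K'/K$ be finite Galois, and let $0<\varepsilon \in vK$.
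For $\sigma \in \Gal(K'/K)$ let $d_\sigma \in \Oo_{\ol K}$, and suppose that some $d_\sigma$ is a unit.
Then there is $\theta \in \Oo_{K'}$ with $v(\sum_\sigma d_\sigma \sigma(\theta)) < \varepsilon$.
\end{lemma}

\begin{proof}
Take $\theta_1,\ldots,\theta_m$ as in (A3), let $\Theta = (\sigma\theta_j)_{\sigma,j}$, and put $e_j = \sum_\sigma d_\sigma\sigma(\theta_j)$.
Multiplying by the adjugate of $\Theta$ expresses each $d_\sigma \det\Theta$ as an $\Oo_{\ol K}$-linear combination of the $e_j$.
So $v(e_j) \le v(\det\Theta) < \varepsilon$ for some $j$.
\end{proof}

\begin{remark}
\label{rem:saturation}
Let $L$ be an $\aleph_1$-saturated henselian valued field and let $G_L$ act with open stabilizers on a countable field $C$.
Each $z \in C$ is fixed by an open normal subgroup of $G_L$, and an equivariant map $\Phi \colon C \to L^{\sep}$ sends $z$ into the corresponding finite extension of $L$.
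Write $\Phi(z)$ in a fixed $L$-basis of that extension.
Then equivariance at $z$ is a first-order condition on the coordinates.
So is any polynomial equation or valuation inequality among finitely many $\Phi(z)$, with coefficients in $L^{\sep}$.
Hence, to find an equivariant embedding subject to countably many such conditions, it is enough to satisfy finitely many of them at a time by an equivariant map on a finite $G_L$-stable subset of $C$.
\end{remark}

\section{Equivariant embeddings}
\label{section:equivariant}

\textbf{For the whole of this section $L$ is an $\aleph_1$-saturated perfect valued field satisfying (A1)--(A3), $\Omega = \ol L$, and $G = G_L$.}
By (A2), $vL$ is dense in $v\Omega$.

A \textbf{$G$-field} is a countable valued field on which $G$ acts by automorphisms of valued fields, with open stabilizers, and trivially on the residue field.
As orbits are finite we have $v(\sigma x) = v(x)$ for all $x$ and $\sigma$.
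Apart from countability, $\Omega$ has all of these properties.

\begin{theorem}
\label{thm:embedding}
Let $B \subseteq C$ be algebraically closed $G$-fields, and suppose that $B$ is also a $G$-stable valued subfield of $\Omega$, with the same action.
Let $\rho \colon \RV(C) \to \RV(\Omega)$ be an equivariant RV-embedding which is the identity on $\RV(B)$.
Then there is an equivariant embedding $C \to \Omega$ over $B$ which induces $\rho$.
\end{theorem}

The main case is that of a curve.

\begin{proposition}
\label{prop:curve}
In the situation of Theorem~\ref{thm:embedding}, let $F \subseteq C$ be a $G$-stable function field in one variable over $B$, and let $H$ be its henselization in $C$.
Then $H$ is $G$-stable, and there is an equivariant embedding $H \to \Omega$ over $B$ which induces $\rho$.
\end{proposition}

\begin{proof}
Stability of $H$ follows from Fact~\ref{fact:ramification}.1.
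Take $y$ as in Fact~\ref{fact:curves}; we refer to the cases (a), (b), (c) of that fact.
The plan is to send $y$ to a generic point $a+s$ of a suitable disc, let $G$ act on the resulting field, and average $s$ to obtain an invariant coordinate on the disc.

\medskip
\emph{Step 1: the centre.}
In cases (b) and (c), choose $a \in \Omega$ with $\rv(a) = \rho(\rv y)$.

In case (a) the set $S = \{v(y-b) : b \in B\}$ is contained in $vB$ and has no largest element.
Fix $b_i \in B$ such that the values $\gamma_i = v(y-b_i)$ are strictly increasing and cofinal in $S$.
We claim that there is $a \in \Omega$ with
\begin{equation}
\label{eq:centre}
v(a-b) = v(y-b) \quad \text{for all } b \in B.
\end{equation}
This needs an argument, as $\Omega$ need not be saturated.
Let $L_y$ be the fixed field of the stabilizer of $y$, a finite extension of $L$.
Fix $i$, take a finite Galois extension $L'/L$ containing $L_y$ and $b_{i+1}$, and let $J = \Gal(L'/L_y)$.
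For $\sigma \in J$ we have $v(y - \sigma b_{i+1}) = \gamma_{i+1}$, so $v(\sigma b_{i+1} - b_{i+1}) \ge \gamma_{i+1}$.
By Lemma~\ref{lem:average} there is $\theta \in \Oo_{L'}$ such that $e = \sum_{\sigma\in J} \sigma\theta$ has value less than $\gamma_{i+1}-\gamma_i$.
Then $a_i = e^{-1}\sum_{\sigma \in J}\sigma(\theta b_{i+1})$ lies in $L_y$, and
\[
a_i - b_{i+1} = e^{-1}\sum_{\sigma \in J} \sigma(\theta)(\sigma b_{i+1} - b_{i+1})
\]
has value greater than $\gamma_i$.
Hence $v(a_i - b_r) \ge \gamma_r$ for all $r \le i$.
Saturation of $L$ gives $a \in L_y$ with $v(a-b_i) \ge \gamma_i$ for all $i$.
Given $b \in B$, take $i$ with $\gamma_i > v(y-b)$.
Then $v(a-b) = v(b_i-b) = v(y-b)$, which is \eqref{eq:centre}.

\medskip
\emph{Step 2: the radius.}
Let $G_0$ be an open normal subgroup of $G$ fixing $y$ and $a$.
Choose a countable $M \preceq L$ such that $\ol M \subseteq \Omega$ contains $B$ and $a$, such that $\rho(\RV(H)) \subseteq \RV(\ol M)$, and such that the fixed field of $G_0$ is $LM_0$ for a Galois extension $M_0/M$ with group $G/G_0$.
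Note that $\ol M$ is $G$-stable.
We choose a cut $v\ol M = D \sqcup U$, with $D < U$, such that both parts are non-empty, $D$ has no largest element, and $U$ has no least element.

In case (a) let $U$ be the set of upper bounds of $S$ in $v\ol M$.
By saturation $S$ has an upper bound in $vL$, and below any upper bound in $v\Omega$ there is a strictly smaller one in $vL$.
So $U$ is as required once we replace $M$ by the union of a suitable countable elementary chain.

In cases (b) and (c) we can write, for $\sigma \in G/G_0$,
\[
\sigma y = c_\sigma y (1+\eta_\sigma), \qquad c_\sigma \in \Oo_B^\times, \quad \eta_\sigma \in \mathfrak m_H.
\]
In case (b) this is because $Hv = Bv$.
In case (c) we take $c_\sigma = 1$, as $G$ fixes the residue of $y$.
Since $\rho$ is equivariant, $\sigma a = c_\sigma a(1+\eta'_\sigma)$ with $\eta'_\sigma \in \mathfrak m_{\ol M}$.
Take a positive $\lambda \in v\ol M$ below all the $v(\eta'_\sigma)$ and below the images under $\rho$ of all the $v(\eta_\sigma)$.
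The interval $(va, va+\lambda)$ of $v\ol M$ is a countable dense linear order, so it contains a cut of the required kind.

Now let $s$ be transcendental over $\ol M$, with value $\delta$ realizing the cut, and put $N = \ol M(s)^h$.
Then $vN = v\ol M \oplus \Zz\delta$ and $Nv = \ol Mv$.
We note that
\begin{equation}
\label{eq:coinitial}
\text{every positive element of $vN$ exceeds some positive element of $vM$.}
\end{equation}
Indeed, suppose $\gamma + r\delta > 0$ with $\gamma \in v\ol M$ and $r > 0$.
Then $-\gamma/r \in D$, and any larger $\gamma' \in D$ satisfies $0 < \gamma + r\gamma' < \gamma + r\delta$.
For $r<0$ argue in the same way with $U$.
Finally, $vM$ is dense in $v\ol M$.

\medskip
\emph{Step 3: an embedding $j \colon H \to N$.}
For every $b \in B$ we have
\[
\rv(a+s-b) = \rho(\rv(y-b)).
\]
In case (a) both sides equal $\rv(b_i-b)$ for large $i$.
In cases (b) and (c) the equality follows from $\rv(a+s) = \rho(\rv y)$, because no element of $B$ has the same leading term as $y$.
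Polynomials over $B$ split into linear factors, so $y \mapsto a+s$ defines an embedding $B(y) \to N$ which induces $\rho$.
By Fact~\ref{fact:ramification}.1 it extends to an embedding $j \colon H \to N$ which induces $\rho$ on $Hv$.
As $\RV(H)$ is generated by $\RV(B(y))$ and $(Hv)^\times$, the embedding $j$ induces $\rho$ on $\RV(H)$.

\medskip
\emph{Step 4: an action of $G$ on $N$.}
For $\sigma \in G$ put $s_\sigma = j(\sigma y) - \sigma a$.
We claim that $v(s_\sigma)$ realizes the cut $(D,U)$.
In cases (b) and (c) we have
\[
s_\sigma = c_\sigma\bigl(s + (a+s)j(\eta_\sigma) - a\eta'_\sigma\bigr),
\]
and this has value $\delta$ by the choice of $\lambda$.

Consider case (a).
Both $j(\sigma y) - \sigma b_i$ and $\sigma a - \sigma b_i$ have value $\gamma_i$.
So $v(s_\sigma) \ge \gamma_i$ for all $i$, and $v(s_\sigma) > D$.
For the other inequality we work in the model $\ol N$ of ACVF.
The valuation on $B$ is non-trivial in case (a), so $B \preceq \ol M \preceq \ol N$.
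Let $c \in \ol M$.
If $v(a-c) \in D$ then $v(a+s-c) = v(a-c) = v(b_i-c)$ for large $i$.
Otherwise $v(a+s-c) = \delta$ and $v(b_i-c) = \gamma_i$, and any given element of $v\ol M$ compares with $\gamma_i$, for large $i$, as it does with $\delta$.
So a ball over $\ol M$ contains almost all of the $b_i$ if it contains $a+s$, and almost none of them otherwise.
By quantifier elimination, every formula over $\ol M$ satisfied by $a+s$ is satisfied by $b_i$ for large $i$.

As $\sigma y \in B(y)^h$, there is a $B$-definable function $g$ with $\sigma y = g(y)$, and then $j(\sigma y) = g(a+s)$.
Suppose that $v(s_\sigma) \ge \gamma$ for some $\gamma \in U$.
Then $v(g(b_i) - \sigma a) \ge \gamma$ for large $i$.
But $g(b_i) \in B$, so $v(g(b_i) - \sigma a) = v(\sigma^{-1}(g(b_i)) - a)$ lies in $S$ by \eqref{eq:centre}.
This contradiction proves the claim.

By the claim and Fact~\ref{fact:ramification}.1 there is a unique embedding $\tilde\sigma \colon N \to N$ which agrees with $\sigma$ on $\ol M$ and sends $s$ to $s_\sigma$.
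It is the identity on $Nv = \ol Mv$, and $\tilde\sigma(j(y)) = \sigma a + s_\sigma = j(\sigma y)$.
Thus $\tilde\sigma \circ j$ and $j \circ \sigma$ agree on $B(y)$ and induce the same map on $Hv$.
By Fact~\ref{fact:ramification}.1,
\[
\tilde\sigma \circ j = j \circ \sigma .
\]
It follows that $\widetilde{\sigma\tau}$ and $\tilde\sigma\tilde\tau$ agree on $\ol M$ and on $j(y) = a+s$, hence on $N$.
The identity of $G$ gives the identity of $N$.
So we have an action of $G$ on the valued field $N$, for which $j$ is equivariant; we drop the tildes.
The subgroup $G_0$ fixes $s$.
The orbit of $s$ is therefore finite, and $v(\sigma s) = \delta$ for all $\sigma$.

\medskip
\emph{Step 5: averaging.}
For $\sigma \in G/G_0$ write
\[
\sigma s = d_\sigma s(1+\xi_\sigma), \qquad d_\sigma \in \Oo_{\ol M}^\times, \quad \xi_\sigma \in \mathfrak m_N.
\]
By \eqref{eq:coinitial} there is a positive $\varepsilon \in vM$ below every $v(\xi_\sigma)$.
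Lemma~\ref{lem:average}, applied to $M_0/M$, gives $\theta \in \Oo_{M_0}$ such that $d = \sum_\sigma d_\sigma\sigma(\theta)$ has value less than $\varepsilon$.
The element
\[
w = \sum_{\sigma \in G/G_0} \sigma(\theta s) = s\Bigl(d + \sum_{\sigma \in G/G_0} d_\sigma\sigma(\theta)\xi_\sigma\Bigr)
\]
is fixed by $G$ and has value $\delta + v(d)$.
This value generates $vN/v\ol M$, so $N = \ol M(w)^h$ by Fact~\ref{fact:curves}(b).

By saturation and the density of $vL$ in $v\Omega$, there is $w' \in L$ whose value realizes the same cut of $v\ol M$ as $v(w)$.
Let $\psi \colon N \to \Omega$ be the embedding over $\ol M$ with $\psi(w) = w'$.
For $\sigma \in G$ the embeddings $\sigma\circ\psi$ and $\psi\circ\sigma$ agree on $\ol M(w)$, hence on $N$.
So $\psi \circ j$ is an equivariant embedding $H \to \Omega$ over $B$.
It induces $\rho$, because $j$ does, $\rho(\RV(H)) \subseteq \RV(\ol M)$, and $\psi$ fixes $\ol M$.
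\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:embedding})]
The field $C$ is algebraic over its fixed field, so $C/B$ has a countable transcendence basis consisting of fixed elements.
Adjoining these one at a time, and taking algebraic closures, reduces us to the case of transcendence degree one.
Then every finite subset of $C$ lies in a $G$-stable function field in one variable over $B$.
Apply Proposition~\ref{prop:curve} and Remark~\ref{rem:saturation}, noting that $\Omega = L^{\sep}$ and that prescribing $\rv(\Phi(z))$ is a valuation inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:complete}}

\textbf{From here to the end of Proposition~\ref{prop:extend}, $L$ is an $\aleph_1$-saturated model of $T_p(\Gamma)$.}
We begin with two lemmas on its Galois group.

\begin{lemma}
\label{lem:H1}
If $V$ is a finite simple $\Ff_p[G_L]$-module then $H^1(G_L,V)$ is uncountable.
\end{lemma}

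\begin{proof}
The normal pro-$p$ subgroup $P_L$ fixes a non-zero vector of $V$, so it acts trivially.
By Fact~\ref{fact:ramification}.2 the image $Z$ of $G_L$ in $\operatorname{Aut}(V)$ is abelian of order $m$ prime to $p$.
It is cyclic because $V$ is simple.
As $L$ contains $\ol\Ff_p$, we have $Z = \Gal(L'/L)$ where $L' = L(u)$ and $u^m \in L^\times$.
Restriction and Artin--Schreier theory give
\[
H^1(G_L,V) \cong H^1(G_{L'},V)^Z \cong \Hom_Z(V^\vee, L'/\wp(L')).
\]
A generator of $Z$ multiplies $u$ by a primitive $m$th root of unity $\zeta$.
For some $j$ the simple module $V^\vee$ is isomorphic to $\Ff_p(\zeta^j)$, with the generator acting as $\zeta^j$.
So $Lu^j$ is a direct sum of copies of $V^\vee$, and the same holds for its image in $L'/\wp(L')$.
This image is interpretable in $L$ and infinite by (A5).
Hence it is uncountable.
\end{proof}

\begin{lemma}
\label{lem:lift}
Let $\alpha \colon G_L \to Q$ and $\beta \colon Q' \to Q$ be surjections of profinite groups, where $Q'$ is second countable and $\ker\beta$ is pro-$p$.
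Then there is a surjection $\varphi \colon G_L \to Q'$ with $\beta\varphi = \alpha$.
\end{lemma}

\begin{proof}
There is a descending sequence of closed normal subgroups of $Q'$, starting at $\ker \beta$ and with trivial intersection, in which each successive quotient is finite and is trivial or minimal normal in the corresponding quotient of $Q'$.
An inverse limit of surjections from a compact group is surjective.
So we may suppose that $V = \ker\beta$ is a finite minimal normal subgroup, that is, a simple $\Ff_p[Q]$-module.

A field of characteristic $p$ has $p$-cohomological dimension at most one \cite[II.2.2]{Se}, so $\alpha$ lifts to a homomorphism $G_L \to Q'$.
The image of any lift meets $V$ in a submodule, so it is either $Q'$ or a complement to $V$.
In the first case we are done.
In the second, $Q' = V \rtimes Q$.
As $H^1(Q,V)$ is countable, Lemma~\ref{lem:H1} gives a cocycle $c \colon G_L \to V$ which does not factor through $Q$.
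The image of the lift $(c,\alpha)$ then meets $V$ non-trivially, so this lift is onto.
\end{proof}

\begin{proposition}
\label{prop:extend}
Let $E$ be a countable model of $T_p(\Gamma)$, and let $A$ be a common valued subfield of $E$ and $L$ over which both are regular.
Then there is an embedding $\Phi \colon E \to L$ over $A$ such that $L/\Phi(E)$ is regular.
\end{proposition}

\begin{proof}
The field $A$ is relatively algebraically closed in $E$.
So it is henselian, contains $\ol\Ff_p$, and has separably closed residue field.
We regard $\ol A$ as a valued subfield of both $\ol E$ and $\ol L$.

\medskip
\emph{Step 1: leading terms.}
Let $a \in A^\times$ and let $m$ be prime to $p$.
By (A1), $v(a)$ is divisible by $m$ in $vE$ exactly when $a$ is an $m$th power in $E$, or equivalently in $A$.
The same holds for $L$, and both value groups are $p$-divisible.
By Fact~\ref{fact:groups} and saturation, the identity on $vA$ extends to an elementary embedding $vE \to vL$.
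Extend it to the divisible hulls, $v\ol E \to v\ol L$.
Choose also an embedding $Ev \to Lv$ over $\ol Av$.

These maps come from an RV-embedding $\rho \colon \RV(\ol E) \to \RV(\ol L)$ which is the identity on $\RV(\ol A)$.
Indeed, $\rho$ is already determined on the divisible subgroup $\RV(\ol A)\cdot(Ev)^\times$.
On a complement of this subgroup, define $\rho$ by composing the map of value groups with a splitting of $\RV(\ol L) \to v\ol L$.
Such a splitting exists because $(Lv)^\times$ is divisible.

\medskip
\emph{Step 2: Galois groups.}
The groups $vE/m\,vE$ are finite, so the elementary embedding $vE \to vL$ induces isomorphisms $vE/m\,vE \to vL/m\,vL$, and hence an isomorphism $v\ol E/vE \to v\ol L/vL$.
We use it to identify the two groups of characters in Fact~\ref{fact:ramification}.2 with a single group $X$.
Let $Q$ be the group of pairs $(\tau,\chi) \in G_A \times X$ such that $\chi$ agrees with $\chi_\tau$ on $v\ol A$.

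The map $G_E \to Q$ given by $\sigma \mapsto (\sigma|_{\ol A},\chi_\sigma)$ is onto.
To see this, note that $G_E \to X$ is onto, that the kernel of $Q \to X$ is $P_A$, and that the surjection $G_E \to G_A$ maps the Sylow subgroup $P_E$ onto $P_A$.
In the same way $G_L \to Q$ is onto.
The kernel of $G_E \to Q$ lies in $P_E$, so Lemma~\ref{lem:lift} gives a surjection $\varphi \colon G_L \to G_E$ over $Q$.

Let $G_L$ act on $\ol E$ through $\varphi$.
The actions on $\ol E$ and $\ol L$ agree on $\ol A$.
On both $\RV(\ol E)$ and $\RV(\ol L)$, an element $\sigma \in G_L$ acts by $r \mapsto \chi_\sigma(vr)r$.
As $\rho$ fixes $\mu$, it is equivariant.

\medskip
\emph{Step 3: the perfect hull.}
The field $L^{\perf}$ has the same value group, residue field, and absolute Galois group as $L$, and it satisfies (A1)--(A3).
Let $L^*$ be an $\aleph_1$-saturated elementary extension of $L^{\perf}$, and let $G_{L^*}$ act on $\ol E$ through the surjection $G_{L^*} \to G_L$.
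Theorem~\ref{thm:embedding} gives an equivariant embedding $\Psi \colon \ol E \to \ol{L^*}$ over $\ol A$.

\medskip
\emph{Step 4: return to $L$.}
Fix $x_0 \in E \setminus E^p$, taking $x_0 \in A$ if $A$ is imperfect.
We claim that there is a $G_L$-equivariant embedding $\Phi \colon E^{\sep} \to L^{\sep}$ over $A^{\sep}$ with $\Phi(x_0) \notin L^p$.
The last condition is first order, and it is automatic when $x_0 \in A$, as $L/A$ is separable.

We use Remark~\ref{rem:saturation}.
Let $Y$ be a finite $G_L$-stable subset of $E^{\sep}$ containing $x_0$.
As $E/A$ is separable, there is a tuple $x = (x_1,\ldots,x_r)$ from $E$, algebraically independent over $A$, such that every element of $Y$ is separable algebraic over $A(x)$.
If $A$ is perfect we can take $x_1 = x_0$, because an element of a function field over a perfect field which is not a $p$th power belongs to a separating transcendence basis.
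For a suitable non-zero $h \in A[x]$, the $G_L$-stable ring $R = A[x,1/h][Y]$ is finite \'etale over $A[x,1/h]$.
It suffices to find an equivariant $A$-algebra homomorphism $f \colon R \to L^{\sep}$ with $f(x_0) \notin L^p$ such that, for $z \in Y$,
\begin{equation}
\label{eq:open}
f(z) = z \text{ if } z \in A^{\sep}, \qquad
vf(z) \ge 0 \text{ if } vz \ge 0, \qquad
vf(z) > 0 \text{ if } vz > 0.
\end{equation}

The action on $R$ factors through $\Gal(L'/L)$ for some finite Galois extension $L'/L$.
The restriction of $\Psi$ is an equivariant homomorphism $R \to L'L^*$ satisfying \eqref{eq:open}.
The existence of such a homomorphism is a first-order statement with parameters in $L$.
As $L^{\perf} \preceq L^*$, there is an equivariant homomorphism $f_0 \colon R \to L'L^{\perf} \subseteq \ol L$ satisfying \eqref{eq:open}.
Note that $f_0(x) \in (L^{\perf})^r$.

Let $W$ be the set of $A$-algebra homomorphisms $R \to \ol L$, with the valuation topology given by the coordinates $f(x_i)$ and $f(z)$ for $z \in Y$.
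By \'etaleness and continuity of roots, $f \mapsto f(x)$ is a local homeomorphism $W \to \ol L^r$.
The conditions \eqref{eq:open} are open; for the first, note that $f(z)$ has only finitely many possible values.
Choose a ball $W_0$ about $f_0$ in $W$ on which \eqref{eq:open} holds and $f \mapsto f(x)$ is injective.
For $\sigma \in G_L$ the map $f \mapsto \sigma^{-1}\circ f\circ\varphi(\sigma)$ permutes the coordinates and applies $\sigma^{-1}$ to them.
It is thus an isometry fixing $f_0$, so it preserves $W_0$.

By (A4), $L$ is dense in $L^{\perf}$.
The set $L \setminus L^p$ is dense in $L$, since a $p$th power can be moved by a small element which is not a $p$th power.
So there is $f \in W_0$ with $f(x) \in L^r$ and $f(x_0) \notin L^p$.
This $f$ takes values in $L^{\sep}$, because $R$ is \'etale over $A[x,1/h]$.
For each $\sigma$, the points $f$ and $\sigma^{-1}\circ f\circ\varphi(\sigma)$ of $W_0$ agree on $x$, so they are equal.
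Hence $f$ is equivariant, and the claim follows.

\medskip
By equivariance $\Phi(E) \subseteq L$.
The field $\Phi(E^{\sep})$ is the separable closure of $\Phi(E)$, and as $\varphi$ is onto, its elements fixed by $G_L$ are those of $\Phi(E)$.
So $\Phi(E)$ is separably closed in $L$.
The $p$-basis $\Phi(x_0)$ of $\Phi(E)$ is not a $p$th power in $L$, so $L/\Phi(E)$ is separable.
Hence it is regular.
\end{proof}

We now prove Theorem~\ref{thm:complete}.
Any finite subset of $A$ lies in a countable elementary substructure of $A$, over which $K$ and $L$ are again regular.
So we may suppose that $A$ is countable.
We may also replace $K$ and $L$ by $\aleph_1$-saturated elementary extensions.
Consider the isomorphisms of valued fields $A_1 \to A_2$, where $A_1 \subseteq K$ and $A_2 \subseteq L$ are countable and $K/A_1$ and $L/A_2$ are regular.
Given such an isomorphism and $c \in K$, take a countable $E \preceq K$ containing $A_1$ and $c$.
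Proposition~\ref{prop:extend} extends the isomorphism to one of the same kind with domain $E$.
By symmetry these isomorphisms form a back-and-forth system, so they are elementary maps.
The identity of $A$ is among them.

For completeness take $A = \ol\Ff_p$, and for regular extensions of models take $A = K$.
A complete recursively axiomatized theory is decidable.

\section{Proof of Theorem~\ref{thm:main}}

\textbf{In Lemma~\ref{lem:model} we allow $k$ to be either $\Ff_q((t))$ or $\Ff_q(t)^h$, and define $k_n$ accordingly.}

\begin{lemma}
\label{lem:model}
The field $k_1$ is a model of $T_p(\Zz[1/p])$, and $k_n$ is a model of $T_p(\Qq)$ for $n \ge 2$.
\end{lemma}

\begin{proof}
Let $K = k_n$.
It is algebraic over $k$ and contains $\ol\Ff_p$, so (A1) holds.

We check (A4).
As $K/k$ is separable algebraic, $t$ is a $p$-basis of $K$.
For $r \ge 1$ there is $\beta_r \in k_1$ with $\wp(\beta_r) = t^{1-rp}$.
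Then $\alpha_r = t^r\beta_r$ satisfies
\[
\alpha_r^p - t = t^{r(p-1)}\alpha_r .
\]
So $\alpha_r$ is integral and $\alpha_r^p \to t$ as $r \to \infty$.
The closure of $K^p$ in $K$ is therefore a subring containing $K^p[t] = K$.

We check (A3).
Let $K'/K$ be finite Galois and let $\theta_1,\ldots,\theta_m \in \Oo_{K'}$ be a basis.
Then $\gamma = v(\det(\sigma_i\theta_j))$ is finite.
Replacing each $\theta_j$ by its $p^r$th root replaces $\gamma$ by $\gamma/p^r$.
As $vK$ is archimedean, this is less than a given $\varepsilon$ for large $r$.
By (A4), $K'$ is dense in $K'K^{\perf} = (K')^{\perf}$.
So we can approximate the roots by elements of $\Oo_{K'}$ without changing the value of the determinant.

We check (A2) and (A5) for $n = 1$.
Frobenius acts on the tame inertia group of $k$ by raising to the $q$th power.
So the maximal tamely ramified subextension of $k_1/k$ is $T = k\ol\Ff_p(\pi)$, where $\pi^{q-1} = t$, and $k_1/T$ is a pro-$p$ extension.
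The group $vk_1$ is $p$-divisible by (A4).
Hence $vk_1 = \Zz[1/p]\,v(\pi)$, which gives (A2).

By Fact~\ref{fact:ramification}.2, for $m$ prime to $p$ the field $k_1$ has a unique cyclic extension of degree $m$, namely $K' = k_1(u)$ with $u^m = \pi$.
The lines in (A5) are the eigenspaces of its Galois group, so it is enough to treat this $u$.
Given $j$, choose $e > 0$ prime to $p$ with $-e \equiv j \pmod m$.
We show that the kernel of the additive map
\[
\ol\Ff_p \to K'/\wp(K'), \qquad c \mapsto cu^{-e},
\]
is contained in $\Ff_q$.
This gives (A5).

The field $T' = T(u)$ is Galois over $k$ and discretely valued with uniformizer $u$, and $K' = k_1T'$.
The subgroup $\Gal(K'/T')$ is central in $\Gal(K'/k)$, since any commutator involving one of its elements is trivial on both $k_1$ and $T'$.
Suppose that $cu^{-e} \in \wp(K')$.
Then the Artin--Schreier character of $G_{T'}$ given by $cu^{-e}$ factors through $\Gal(K'/T')$.
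So the class of $cu^{-e}$ in $T'/\wp(T')$ is fixed by $\Gal(T'/k)$.
Applying the automorphism which fixes $u$ and raises constants to the $q$th power, we get $(c^q-c)u^{-e} \in \wp(T')$.
The order of a pole of an element of $\wp(T')$ is divisible by $p$, so $c^q = c$.

Finally let $n \ge 2$.
Then $k_n$ contains $\ol\Ff_p$ and all $t^{1/m}$ with $m$ prime to $p$, so it contains the maximal tamely ramified extension of $k$.
With (A4) this gives $vk_n = \Qq$.
The group $G_{k_n}$ is the $n$th closed derived subgroup of $G_k$, and it lies in the wild inertia group $P$ of $k$.
So only $m=1$ occurs in (A5).
The group $P$ is free pro-$p$ of infinite rank: it has cohomological dimension at most one, and the elements $c/t$ with $c \in \ol\Ff_p$ give distinct characters of it.
The normal subgroup $G_{k_n}$ contains the $n$th derived subgroup of $P$, so it is non-trivial.
A non-trivial closed normal subgroup of a free pro-$p$ group of infinite rank has infinite rank \cite[Section 8.6]{RiZa}.
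Hence $k_n/\wp(k_n) \cong H^1(G_{k_n},\Ff_p)$ is infinite.
\end{proof}

From now on $k = \Ff_q((t))$ again.

\begin{lemma}
\label{lem:roots}
There is an algorithm which decides whether a given $f \in \Ff_p(t)[X]$ has a root in $k_n$.
\end{lemma}

\begin{proof}
Factorizations, splitting fields, and Galois groups over $\Ff_q(t)$ can be computed \cite[Chapter 19]{FJ}.
As $k_n/\Ff_q(t)$ is separable, we may discard inseparable and repeated irreducible factors, and suppose that $f$ is separable.
Let $J$ be its Galois group over $\Ff_q(t)$ and let $J_0 \le J$ be its Galois group over $k$, which is defined up to conjugacy.
Then $f$ has a root in $k_n$ exactly when the $n$th derived subgroup of $J_0$ fixes a root of $f$.
So it is enough to compute $J_0$.

A subgroup of $J$ contains a conjugate of $J_0$ exactly when its fixed field embeds in $k$ over $\Ff_q(t)$.
It therefore suffices to decide whether a monic separable $g \in \Ff_q[t][X]$ has a root in $\Ff_q[[t]]$.
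Let $e$ be the order at $t$ of the discriminant of $g$.
By Hensel's lemma, $g$ has such a root if and only if it has a root modulo $t^{2e+1}$, and this is a finite search.
\end{proof}

We turn to Theorem~\ref{thm:main}.
Part (3) follows from Lemma~\ref{lem:model} and the completeness of $T_p(\Gamma)$.

For part (2), let $k'_n$ be the field built from $\Ff_q(t)^h$.
By Krasner's lemma, restriction is an isomorphism between the absolute Galois groups of $k$ and $\Ff_q(t)^h$.
It matches their derived series, so $k'_n$ is contained in $k_n$ and is separably closed in it.
Both fields have $p$-basis $t$.
So $k_n/k'_n$ is a regular extension of models, and Theorem~\ref{thm:complete} applies.

For part (1), let $\Gamma$ be as in Lemma~\ref{lem:model}.
Add to $T_p(\Gamma)$ the following axioms: $v(t) > 0$; $t$ is not a $p$th power; and, for each $f \in \Ff_p[t][X]$, whichever of ``$f$ has a root'' and its negation holds in $k_n$.
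By Lemma~\ref{lem:roots} the resulting theory is recursively axiomatized.
It holds in $k_n$, and we show that it is complete.

Let $K$ and $L$ be models, and let $A_K$ and $A_L$ be the relative algebraic closures of $\Ff_p(t)$ in them.
As $t \notin K^p$, the element $t$ is transcendental, $A_K/\Ff_p(t)$ is separable, and $K/A_K$ is regular.
The same holds for $L$.
The same polynomials over $\Ff_p(t)$ have roots in $A_K$ and in $A_L$, so these fields are isomorphic over $\Ff_p(t)$ \cite[Lemma 20.6.3]{FJ}.
After identifying them we have two henselian valuations of rank one on a single field, both extending the $t$-adic valuation.
If the field is not separably closed then they are equal, by the theorem of F.~K.~Schmidt \cite[Theorem 4.4.1]{EP}.
Otherwise they are conjugate over $\Ff_p(t)$.
In either case $A_K$ and $A_L$ are isomorphic as valued fields over $\Ff_p(t)$.
By Theorem~\ref{thm:complete} we have $(K,t) \equiv (L,t)$.
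This proves Theorem~\ref{thm:main}.

\begin{proof}[Proof (of Corollary~\ref{cor:uniform})]
Let $T_0$ be the theory of henselian valued fields whose residue field is algebraically closed of characteristic zero and whose value group $\Delta$ is regularly dense with $[\Delta:\ell\Delta] = \ell$ for every prime $\ell$.
It is complete, by the Ax--Kochen--Ershov theorem and Fact~\ref{fact:groups}.
Any finitely many of its axioms hold in $\Ff_q((t))^{\ab}$ once $p$ exceeds a bound which can be read off from them.

Given a sentence, search for a proof from $T_0$ of it or of its negation.
If the negation is provable then the sentence fails for large $p$.
Otherwise it holds for all $p$ above a computable bound.
For each of the finitely many remaining primes, apply the decision procedure for $T_p(\Zz[1/p])$, which treats all powers $q$ of $p$ at once.
\end{proof}

\section{Final remark}

Our results do not decide the theory of $\Ff_q((t))$ itself, and the proof does not adapt to that field.
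Axiom (A3) fails there, so the loss $v(d)$ in Step 5 of Proposition~\ref{prop:curve} can no longer be made smaller than the non-linear terms $v(\xi_\sigma)$.
Axiom (A4) fails as well, so points over the perfect hull cannot in general be moved into the field.
Both axioms hold as soon as the Artin--Schreier roots $\beta_r$ of Lemma~\ref{lem:model} are adjoined.

\end{document}
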